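\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\cF{\mathcal F}\def\cM{\mathcal M}\def\cB{\mathcal B}\def\cA{\mathcal A}
\def\cC{\mathcal C}\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cP{\mathcal P}
\def\mm{\mathfrak m}\def\sP{\mathsf P}\def\sD{\mathsf D}\def\sR{\mathsf R}
\def\EE{\mathbb E}\def\ep{\varepsilon}
\def\hol{\operatorname{hol}}\def\re{\operatorname{Re}}
\newtheorem{theo}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{exam}{Example}
\numberwithin{equation}{section}

\title{Exponential Mixing for Foliations with Negatively Curved Leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth foliation of a closed manifold with negatively curved leaves, whose u-Gibbs states have negative normal Lyapunov exponents. Time averages along almost every leaf geodesic are known to converge to one of finitely many SRB measures. We show that these measures are exponentially mixing, and that large spheres in the leaves equidistribute exponentially fast, uniformly in their center. The only possible exception occurs when, over some minimal set, a point at infinity of each leaf can be chosen continuously. The dimension and codimension are arbitrary, and no pinching or domination is assumed. For minimal foliations, and for all foliations of codimension one, we obtain a necessary and sufficient condition: exponential mixing fails exactly when a closed $1$-form on the manifold restricts to the differential of a Busemann function on every leaf.
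\end{abstract}

\section{Introduction}

\subsection{Time averages versus mixing}

On a closed manifold of negative curvature the geodesic flow is not only ergodic but exponentially mixing \cite{D1,L}. For the geodesic flow along the leaves of a foliation, the general theory describes time averages. The purpose of this paper is to remove the averaging and to give an exponential rate.

Throughout, $M$ is a closed connected manifold with a $C^\infty$ foliation $\cF$ and a $C^\infty$ Riemannian metric for which the leaves have dimension at least $2$ and negative sectional curvature. We write $X_t$ for the foliated geodesic flow on $T^1\cF$, $\pi:T^1\cF\to M$ for the projection, and $Leb_x$ for the spherical probability on $T^1_x\cF$. A \emph{u-Gibbs state} is an invariant probability which is absolutely continuous along unstable horospheres. We assume:

\medskip\noindent
(N) \emph{All normal Lyapunov exponents of all ergodic u-Gibbs states are negative.}
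\medskip

Under (N), Bonatti, G\'omez-Mont and Mart\'{\i}nez \cite{BGM}, adapting \cite{BV}, proved that there are finitely many ergodic u-Gibbs states $\mu_i$, and that their basins $B_i$ cover almost all of every fiber $T^1_x\cF$. Put $\Lambda_i=\operatorname{supp}\mu_i$ and $\cM_i=\pi(\Lambda_i)$. They also showed that the \emph{visibility function} $f_i(x)=Leb_x(B_i)$ is continuous and equals $1$ on $\cM_i$. Using the work of Deroin and Kleptsyn \cite{DK}, they verified (N) for transversely conformal foliations with hyperbolic leaves and no transverse invariant measure. Alvarez and Yang \cite{AY} extended this to variable negative curvature.

These hypotheses do not imply mixing: see the example at the end of the paper. The contact structure of a leaf separates two unstable manifolds of that leaf. But an SRB measure may see only one center unstable manifold in each leaf. One must then compare manifolds in different leaves, and the variation of the metric can cancel the effect of the contact structure.

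\subsection{Exponential equidistribution}

\begin{defi}
A minimal set of $\cF$ is \emph{pointed} if it carries a continuous vector field, tangent to the leaves, which lifts on the universal cover of each leaf to the gradient of a Busemann function.
\end{defi}

For hyperbolic surfaces this means that the leaves are the orbits of a locally free action of the affine group \cite{MMV}. In general the fundamental group of a leaf of a pointed set fixes a point at infinity. It has no parabolic elements, since the injectivity radius is bounded below, so it is trivial or cyclic. Hence one leaf with non-cyclic fundamental group prevents a minimal set from being pointed.

\begin{theo}\label{t1}
Assume (N). There are $C,\delta>0$ such that, for all $t\ge0$ and all $C^1$ functions $\varphi,\varphi'$ on $T^1\cF$:

1) If $\cM_i$ is not pointed, then
$$\Big|\int\varphi'\cdot\varphi\circ X_t\,d\mu_i-\mu_i(\varphi')\mu_i(\varphi)\Big|\le Ce^{-\delta t}\|\varphi\|_{C^1}\|\varphi'\|_{C^1}.$$

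2) If no minimal set is pointed, then for every $x\in M$
$$\Big|\int_{T^1_x\cF}\varphi\circ X_t\,dLeb_x-\sum_if_i(x)\mu_i(\varphi)\Big|\le Ce^{-\delta t}\|\varphi\|_{C^1}.$$
\end{theo}

By \cite{AY}, the theorem applies to every transversely conformal foliation with negatively curved leaves and no transverse invariant measure. In codimension zero it is Liverani's theorem for geodesic flows.

\subsection{Minimal foliations and codimension one}

Many pointed sets are exponentially mixing too. In two cases we find exactly which.

\begin{theo}\label{t2}
Assume (N), and that $\cF$ is minimal or has codimension one. Exactly one of the following holds.

1) Both estimates of Theorem \ref{t1} hold, the first for every $i$.

2) $\cF$ is minimal, and there is a smooth closed $1$-form on $M$ whose restriction to each leaf lifts to the differential of a Busemann function.

In the second case the correlations of $C^1$ functions do not even satisfy a uniform superpolynomial bound.
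\end{theo}

\begin{corol}\label{c1}
Let $\cF$ be a smooth foliation by surfaces, without transverse invariant measure, of a closed $3$-manifold which is not a torus or Klein bottle bundle over the circle. Then the estimates of Theorem \ref{t1} hold for every smooth metric with negatively curved leaves.
\end{corol}

Such metrics always exist, by a theorem of Ghys proved in \cite{AY}.

We prove Theorem \ref{t1} under a non-integrability condition (NI), stated in section 5, which is weaker than not being pointed. For a pointed minimal set different from $M$, in codimension at least two, we do not know whether (NI) is necessary. As in \cite{AY}, we need smooth data, whereas \cite{BGM} has statements in lower regularity.

In sections 2 and 3 we reduce the problem to a high frequency estimate, following \cite{D2,L,GL}. In section 4 we construct an ideal which measures the variation of the metric from leaf to leaf. The construction is modelled on Schlessinger's hulls \cite{S}, and the alternative between smooth and rough terms behind it appears in the work of Tsujii and Zhang \cite{TZ} on Anosov flows in dimension three. Section 5 gives a non-concentration estimate and section 6 the cancellation. There we use Dolgopyat's method \cite{D1} in the form of an uncertainty principle, as in \cite{DJ}. The plan of playing a sparse set of bad frequencies against a non-concentrated measure is Khalil's \cite{K}, and the use of high derivatives is in the spirit of Yomdin \cite{Y}. Section 7 completes the proofs.

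\section{Center unstable plaques}

We write $c,C$ for positive constants which may change from line to line. We rescale the metric so that $X_1$ expands unstable leaves by a factor of at least $100$.

\subsection{Plaques}

A center unstable leaf is the graph of $\nabla\beta$, where $\beta$ is a Busemann function on the universal cover of a leaf. We identify it with that cover. Then $X_t$ becomes the gradient flow $\phi_t$, and the unstable leaves are the level sets of $\beta$.

Fix a finite atlas of small foliated charts $B\times Z$ and a smooth partition of unity. A \emph{plaque} is a pair $p=(s,\beta)$, with $s\in Z$ and $\beta$ a Busemann function restricted to $B\times\{s\}$. We let $\beta$ vanish at the center of $B$, except when it is obtained by continuation from another plaque. For two plaques of a chart, put
$$d_x(p,p')=|s-s'|+|j^2_x(d\beta-d\beta')|,$$
where $j^m_x$ denotes the $m$-jet at $x$.

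We use the standard consequences of uniform hyperbolicity in the leaves. All derivatives of $d\beta$ are bounded. On unit horospherical discs, all derivatives of $\phi_{-t}$ are $O(e^{-ct})$, and the Jacobian has bounded distortion in every $C^k$ norm. A plaque depends H\"older continuously on any one of its vectors, in every $C^k$ norm on every bounded region, with an exponent independent of $k$ and of the region.

In a chart, $\mu_i$ is the integral of uniformly smooth positive densities on the plaques against a measure $\nu_i$ on the set of plaques. Continuation along $\phi_t$ multiplies $\nu_i$ by the inverse Jacobian, up to a bounded factor.

By the results of \cite{BGM} quoted above, and the absolute continuity of the center stable foliation in the leaves, almost every point of each center unstable leaf lies in some basin. It lies in $B_i$ if the leaf is over $\cM_i$. So the closure of every center unstable leaf over $\cM_i$ contains $\Lambda_i$, and the $\cM_i$ are the minimal sets of $\cF$.

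\subsection{Contraction}

Let $\hol_t$ be the holonomy along the geodesic segment of length $t$ directed by $v$.

\begin{lemm}\label{ld}
There are a Lipschitz function $\lambda$ and small $a,c_0>0$ such that $\|D\hol_t\|\le C\exp\int_0^t\lambda(X_\tau v)d\tau$ and, on every plaque $p$,
$$\int_p\exp\Big(a\int_0^t\lambda(X_\tau v)\,d\tau\Big)dv\le Ce^{-3ac_0t}.$$
\end{lemm}

\begin{proof}
Take $\lambda=\frac1L\log\|D\hol_L\|$, with $L$ so large that $\mu_i(\lambda)<-c$ for all $i$. The first inequality follows by cutting the geodesic into segments of length $L$ and averaging over the starting time.

Take subsets of plaques with volumes bounded below, and times $t_n\to\infty$. Every limit of the corresponding time averages of normalized volume is invariant and absolutely continuous along unstable leaves, hence is a u-Gibbs state. Therefore the volume of $\{\int_0^t\lambda>-ct\}$ tends to $0$, uniformly in $p$.

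Let $z(t)$ be the supremum over $p$ of the integral in the statement. By bounded distortion, $z(t+t')\le Cz(t)z(t')$ with $C$ independent of $a\le1$. Taking $a=A/t$, with $A$ and then $t$ large, gives $Cz(t)<1$.
\end{proof}

Put $\sP_t(v)=\sup_{\tau\le t}\exp(c_0\tau+\int_0^\tau\lambda)$ and $\sP=\sP_\infty$. Then $\int_p\sP^a\le C$.

\begin{lemm}\label{cont}
Let $v\in p$ be based at $x$, put $d=d_x(p,p')$, and assume $\sP_t(v)d\le c$. Then $p'$ can be continued along the geodesic of $v$, and at each time $\tau\le t$ it is at distance $O(\sP_te^{-c_0\tau}d)$ from the continuation of $p$. The backward gradient lines issued from the final point are that close too, and their Jacobians have ratio $1+O(\sP_td)$. On a ball of radius $c/\sP_t$, the map $\hol_\tau$ has $C^K$ norm at most $C_K\sP_t^Ke^{-c_0\tau}$.

If the plaques lie in the same leaf, the factor $\sP_t$ can be omitted from the estimates on plaques, and $\beta'$ may also be the distance to a far point.
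\end{lemm}

\begin{proof}
Measure the transverse displacement $s$ by $\exp(\frac1L\int_0^L\log|D\hol_\tau s|\,d\tau)$. Then $\frac d{d\tau}\log|s|\le\lambda+C|s|$. This bounds $s$ and $D\hol_\tau$, and the chain rule bounds the higher derivatives.

Subtracting the two eikonal equations shows that $\beta'-\beta$ has derivative $O(|s|)$ along the mean of the two gradients. The backward flow of this field contracts horospherical directions. So the jets of $d\beta'-d\beta$ at time $\tau$ are bounded by $Ce^{-c\tau}d+C\int_0^\tau e^{-c(\tau-\tau')}|s_{\tau'}|d\tau'$, and we may assume $c_0<c$. Finally, $\phi_{-t}$ does not increase distances, since $\beta$ is convex. The remaining estimates follow by integration.
\end{proof}

\subsection{Cutting the image of a plaque}

Let $g$ be compactly supported in $B$, and let $\kappa$ be a fixed bump function of integral one. Regarding $g$ as a density on $p$, put $g^T=\int\kappa(t-T)(\phi_t)_*g\,dt$. The partition of unity splits $g^T$ into \emph{pieces} $g_j$ carried by plaques $p_j$.

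The \emph{shadow} $S_j$ is the set of points of the initial horosphere whose geodesics cross $p_j$. Let $w_j$ be its measure. The shadows have bounded overlap, $\sP_T$ varies by a bounded factor on each of them, and
\begin{equation}\label{pieces}
\|g_j\|_{C^r}\le C_rw_j\|g\|_{C^r},\qquad \|g_j\|_{C^1}\le Cw_j\big(\|g\|_{C^0}+e^{-cT}\|g\|_{C^1}\big).
\end{equation}
In the second inequality, derivatives along the flow fall on $\kappa$.

\section{The spectrum of the flow}

Let $\cP$ be either the set of all plaques or the set of those contained in one $\Lambda_i$. For $\psi\in C^\infty(T^1\cF)$ and $z\in\mathbb C$, define
$$\ell^z_{p,g}(\psi)=\int ge^{-z\beta}\psi(\nabla\beta)\,d\mathrm{vol},\qquad \mathsf a_r(p)=\sup_{\|g\|_{C^r}\le1}|\ell^z_{p,g}(\psi)|,$$
and $|\psi|_{r,z}=\sup_\cP\mathsf a_r$. Write $\ell=\ell^0$. Let $[\psi]$ be the least constant such that, for $p,p'\in\cP$,
$$|\ell_{p,g}(\psi)-\ell_{p',g}(\psi)|\le[\psi]\,\|g\|_{C^2}\sup_{x\in\operatorname{supp}g}d_x(p,p')^a.$$
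Let $\cB$ be the Hausdorff completion for $\|\psi\|=|\psi|_{1,0}+[\psi]$. Then $|\cdot|_{2,0}$ is a norm on $\cB$, and by Ascoli's theorem the unit ball of $\cB$ is precompact for it.

If $\varphi=(z-X)\psi$, then $\psi-e^{-zt}\psi\circ X_t=\int_0^te^{-z\tau}\varphi\circ X_\tau d\tau$. With $\langle z\rangle=1+|z|$ and $\re z$ bounded, this gives
\begin{equation}\label{push}
\ell^z_{p,g}(\psi)=\sum_j\ell^z_{p_j,g_j}(\psi)+O\big(C^T\langle z\rangle\|g\|_{C^1}\|\varphi\|\big).
\end{equation}
On the right $\beta$ is continued from $p$, so it equals $T+O(1)$.

\begin{lemm}\label{LY}
The flow defines a strongly continuous semigroup on $\cB$, bounded for $|\cdot|_{2,0}$. For $\re z\ge-c$ and bounded above,
$$|\psi|_{1,z}\le C|\psi|_{2,z}+C\langle z\rangle\|\varphi\|,\qquad \|\psi\|\le C\langle z\rangle^2(|\psi|_{2,z}+\|\varphi\|).$$
\end{lemm}

\begin{proof}
Bounded distortion shows that the flow is bounded for $|\cdot|_{r,0}$. Push $g$ forward by $\phi_T$ along $p$ and along $p'$, whose distance $d$ on $\operatorname{supp}g$ is small in terms of $T$. Corresponding pieces differ by $C_Td\|g\|_{C^2}$ in $C^1$. They are carried by plaques at distance $C\sP_Te^{-c_0T}d$. Since $\sum w_j\sP_T^a\le C$,
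$$[\psi\circ X_T]\le Ce^{-ac_0T}[\psi]+C_T|\psi|_{1,0}.$$
Larger values of $d$ are covered by the last term. This proves the first assertion, and for $T$ large and fixed it gives $[\psi]\le C(|\psi|_{1,0}+\|\varphi\|)$.

Next let $\|g\|_{C^1}\le1$. By mollification, $g$ is the sum of a function of $C^2$ norm $C/\ep$ and a remainder of $C^0$ norm $\ep$ and bounded $C^1$ norm. Applying (\ref{push}) and (\ref{pieces}) to the remainder gives
$$|\psi|_{1,z}\le C\ep^{-1}|\psi|_{2,z}+Ce^{-T\re z}(\ep+e^{-cT})|\psi|_{1,z}+C^T\langle z\rangle\|\varphi\|.$$
Choose $T$ and then $\ep$ so as to absorb the middle term. Finally, $|\psi|_{1,0}\le C\langle z\rangle|\psi|_{1,z}$.
\end{proof}

By compactness, $z-X$ is semi-Fredholm for $\re z>-c$. It is invertible for large $\re z$, so it is Fredholm of index zero there, and the spectrum in this half plane consists of isolated eigenvalues. Boundedness for $|\cdot|_{2,0}$ excludes eigenvalues with positive real part, and Jordan blocks on the imaginary axis. Writing $\sR(z)=(z-X)^{-1}$, the projector at $ib$ is thus $\lim_{\ep\downarrow0}\ep\sR(ib+\ep)$. The projector $\Pi$ at $0$ is therefore given, for smooth $\varphi$, by
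\begin{equation}\label{proj}
\ell_{p,g}(\Pi\varphi)=\sum_i\mu_i(\varphi)\int_{p\cap B_i}g.
\end{equation}

\begin{lemm}\label{sup}
If $|\re z|\le c$ and $n\ge1$, then
$$|\psi|_{2,z}\le Ce^{2n|\re z|}\Big(\max_i\int\mathsf a_2\,d\nu_i+e^{-cn}\langle z\rangle^2\|\psi\|\Big)+C^n\langle z\rangle\|\varphi\|,$$
where the maximum is over the charts and over the $\Lambda_i$ represented in $\cP$.
\end{lemm}

\begin{proof}
All nonzero points $z'$ of the spectrum satisfy $|1-z'|\ge1+c$. So $\sR(1)^n=\Pi+O(e^{-cn})$. This operator averages the flow against the density $t^{n-1}e^{-t}/(n-1)!$, which for large $n$ has most of its mass in $[n/2,2n]$.

The function $\mathsf a_2$ is H\"older with constant $C\langle z\rangle^2\|\psi\|$. Using cutoffs in the charts, it gives a H\"older function $\Xi\ge0$ on $T^1\cF$, with $\mu_i(\Xi)\le C\max\int\mathsf a_2d\nu_i$, such that $\sum_jw_j\mathsf a_2(p_j)$ is bounded by a constant times the integral of $\Xi\circ X_T$ over an enlarged copy of $p$. Apply the estimate for $\sR(1)^n$ to a smoothing of $\Xi$ at a suitable scale $e^{-cn}$. For some $T\in[n/2,2n]$, the integral is at most $C\max\mu_i(\Xi)+Ce^{-cn}\langle z\rangle^2\|\psi\|$. Use this $T$ in (\ref{push}).
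\end{proof}

\section{Extending Busemann functions across the leaves}

Fix $\Lambda=\Lambda_i$ and $\nu=\nu_i$. Since all center unstable leaves in $\Lambda$ are dense, a semicontinuous integer valued function which is constant on these leaves is constant.

\subsection{The obstruction ideal}

The normal exponential map identifies a small vector $s$ in the normal space at $x$ with a nearby leaf. Over a bounded simply connected region this leaf is a graph. We transfer its functions and its metric $g_s$ to the leaf of $x$.

Let $\mathcal O_x$ be the algebra of formal power series in $s$, with maximal ideal $\mm$. Holonomy gives a flat connection $d$ on $\mathcal O$ along the leaves. We pull everything back to $\Lambda$. A section is \emph{regular} if it is smooth along center unstable leaves and all its leafwise derivatives are continuous on $\Lambda$. Conditions on formal series are understood modulo each $\mm^K$. For a regular section $u$ of $\mm$, put
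$$E(u)=\tfrac12\big(|d\beta+du|^2_{g_s}-1\big)\in\mm .$$

Let $\cR$ be a continuous parallel subquotient of some $\mm/\mm^K$, with a regular section $E$. For $\zeta\in\cR^*$, extended parallelly along the leaf, define
$$\Psi_\zeta(y)=\int_0^\infty\zeta\big(E(X_ty)\big)\,dt.$$
By Lemma \ref{cont}, $|\zeta_t|\le C\sP^Ce^{-ct}|\zeta|$. So the integral converges almost everywhere, and $|\Psi_\zeta|\le C\sP^C|\zeta|$. It depends continuously, in measure, on the plaque and on $\zeta$.

\begin{lemm}\label{smooth}
Let $\cT_v$ be the space of $\zeta$ for which $\Psi_\zeta$ agrees almost everywhere near $v$ with a $C^\infty$ function. Then $\cT$ is a continuous parallel subbundle, and the smooth representatives form a regular section of $\cT^*$. Moreover, there is $k_0$ such that $C^{k_0}$ may replace $C^\infty$ in the definition.
\end{lemm}

\begin{proof}
Define $\cT^k$ in the same way with $W^{k,\infty}$. Choose $v$ maximizing $\dim\cT^k_v$. Moving $v$ slightly in its leaf, we may assume that its forward orbit is dense. For $\zeta\in\cT^k_v$ and $t$ large, let $n_k(t)$ be the $W^{k,\infty}$ norm of $\Psi_\zeta$ on the unit unstable disc at $X_tv$. Since $X\Psi_\zeta=-\zeta(E)$,
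$$n_k(t+L)\le C_ke^{-ckL}n_k(t)+C_{k,L}\big(n_{k-1}(t)+|\zeta_t|\big).$$
Outside a set of arbitrarily small measure, $|\Psi_\zeta|$ is bounded by a constant times $|\zeta_t|$. So interpolation gives $n_{k-1}\le\ep n_k+C_\ep|\zeta_t|$ for every $\ep>0$. Also $|\zeta_{t+L}|\ge C^{-L}|\zeta_t|$, with $C$ independent of $k$. For $k$ and then $L$ large, it follows that $n_k(t)/|\zeta_t|$ is eventually bounded by a constant depending only on $k$.

Passing to limits, at every point of $\Lambda$ there is a subspace of the maximal dimension satisfying this bound on the unit disc. By maximality it equals $\cT^k$. Hence $\cT^k$ is parallel and continuous, with uniform bounds. These bundles decrease with $k$, so they stabilize.
\end{proof}

\begin{prop}\label{ideal}
There are a parallel family of ideals $I\subset\mm$, continuous modulo each $\mm^K$, and a regular section $u$ of $\mm$, with the following properties. The quotient $\cR=I/\mm I$ is a continuous parallel subquotient of some $\mm/\mm^K$. We have $E=E(u)\in I$. For $0\ne\zeta\in\cR^*$, the function $\Psi_\zeta$ does not agree almost everywhere with a $C^{k_0}$ function on any open subset of an unstable leaf.
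\end{prop}

\begin{proof}
We construct continuous parallel ideals $J_K\supset\mm^K$ and regular $u_K$ with $E(u_K)\in J_K$. Start with $J_1=\mm$ and $u_1=0$.

The ideal $\mm J_K$ has constant codimension, by semicontinuity. Apply Lemma \ref{smooth} to $E(u_K)$ in $J_K/\mm J_K$, and let $J_{K+1}\subset J_K$ be the annihilator of $\cT$. It contains $\mm J_K$, so it is an ideal. The smooth representatives form a section of $J_K/J_{K+1}$. Lift it to a regular section $w$ of $J_K$, and put $u_{K+1}=u_K+w$. Since
$$E(u_K+w)\equiv E(u_K)+Xw\pmod{\mm J_K},$$
we have $E(u_{K+1})\in J_{K+1}$. Replacing $u_K$ by $u_{K+1}$ subtracts the smooth function $\zeta(w)$ from $\Psi_\zeta$. So for $E(u_{K+1})$, no nonzero functional on $J_{K+1}/\mm J_K$ has smooth $\Psi_\zeta$.

We claim that $J_K=J_{K+1}+\mm^K$. This is clear for $K=1$. By induction, $\mm J_{K-1}=\mm J_K+\mm^K$. A functional on $J_K$ which kills $J_{K+1}+\mm^K$ therefore belongs to $\cT$ and is a functional on $J_K/\mm J_{K-1}$. By the previous paragraph it vanishes, which proves the claim.

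We may thus take $w\in\mm^K$, and $u_K$ converges formally to some $u$. The ideal $I=\bigcap J_K$ satisfies $J_K=I+\mm^K$ and contains $E(u)$. By the Artin--Rees lemma, $I/\mm I=J_{K+1}/\mm J_K$ for large $K$. This $K$ is uniform, since the dimensions on the right are constant on $\Lambda$. Lemma \ref{smooth} provides $k_0$.
\end{proof}

\subsection{Comparing two plaques}

Choose a regular linear splitting $\cR\to I$. By Borel's lemma, realize it and $u$ by smooth functions of $s$, regular in the base point. Let $\beta$ be a plaque of $\Lambda$, and $\beta'$ a nearby plaque in the leaf $s$. Evaluating the splitting at $s$ gives an element $\zeta\in\cR^*$. Define
$$\theta=\beta'-\beta-u(s),\qquad \rho=|\zeta|+|d\theta|.$$

By Nakayama's lemma the splitting generates $I$. The coefficients modulo $\mm^K$ are uniformly bounded, because the ranks are constant. So if the Taylor series of $f$ lies in $I$, with class $\bar f\in\cR$, then for every large $K$
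\begin{equation}\label{div}
f(s)=\zeta(\bar f)+O_K\big(\|f\|_{C^K}(|s||\zeta|+|s|^K)\big).
\end{equation}
In particular $\zeta$ is parallel up to errors of this size. Subtracting the equations satisfied by $\beta'$ and $\beta+u$ gives
\begin{equation}\label{transport}
Y\theta=-E(s),\qquad Y=\tfrac12\nabla_{g_s}(\beta'+\beta+u).
\end{equation}
The field $Y$ is $C^\infty$ close to $X$. The function $E(s)$ and its leafwise derivatives have Taylor series in $I$.

\begin{lemm}\label{tail}
Suppose the two plaques are continued for all time along a geodesic $\gamma$, as in Lemma \ref{cont}. Suppose $\gamma$ starts within $1/2$ of the center of a unit horospherical disc on which $\rho+|s|^K\le r$. Put $\Delta=\lim(\beta'-\beta)(\gamma(t))$. Then $\rho$, on the ball of radius $1/4$ about $\gamma(t)$, and $|\Delta-\theta(\gamma(t))|$ are at most $C\sP^Ce^{-ct}r$. The constants depend on $K$.
\end{lemm}

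\begin{proof}
Compose the generators of $I$ at time $t$ with $\hol_t$, and apply (\ref{div}). This bounds $\zeta_t$. The backward flow of $Y$ contracts horospherical directions, so (\ref{transport}) bounds $d\theta$. Integrating $d\theta$ along $\gamma$ gives the last estimate, since $u(s_t)\to0$.
\end{proof}

\section{Non-concentration}

We say that $\Lambda$ satisfies (NI) if there is $K_0$ with the following property.

\medskip\noindent
(NI) \emph{For every $R$ there are pairs of center unstable leaves of $\Lambda$ which are arbitrarily close over a ball of radius $R$, and satisfy $\rho>|s|^{K_0}$ throughout this ball.}
\medskip

If $\cM_i$ is not pointed, then (NI) holds. Indeed $\pi$ is then not injective on $\Lambda$, so $\Lambda$ contains the gradients of two Busemann functions of one leaf with different centers. These gradients are everywhere distinct, and they are close far from the geodesic joining the centers. For this pair $s=0$ and $\rho>0$.

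Differentiating (\ref{transport}) once and using (\ref{div}), we find $C_2>1$, \emph{independent of $K$}, with the following property. If $x'$ is the image of $x$ under the flow of $Y$ for a time at most $1$, and $s$ is small in terms of $K$, then
\begin{equation}\label{back}
\rho(x)\le C_2\,\rho(x')+C_K|s|^K.
\end{equation}

\begin{prop}\label{frost}
Assume (NI). There is $\alpha>0$ with the following property. Let $\Sigma$ be the set of vectors of $\Lambda$ based on a transversal $\{x\}\times Z$, identified with the plaques through them. Suppose $\cA\subset\Sigma$ has small diameter, and $\rho\le r$ at $x$ for every pair of elements of $\cA$. Then $\nu(\cA)\le Cr^\alpha$.
\end{prop}

\begin{proof}
Fix $K>K_0$ with $e^{c_0K}>2C_2$. We may assume $r$ is small. Put $n=\lfloor\log(1/r)/(2\log C_2)\rfloor$.

\emph{Good times.} Call $k$ \emph{contracting} for $v\in\Sigma$ if $\int_{-k}^{-j}\lambda(X_\tau v)d\tau\le-c_0(k-j)$ for all integers $0\le j\le k$. By Lemma \ref{ld} and the invariance of $\mu_i$, we have $\int_{-n}^0\lambda\le-2c_0n$ outside a set of $\nu$-measure $Ce^{-cn}$. Discard this set. By Pliss's lemma, every remaining $v$ has at least $c_1n$ contracting times $k\le n$, for some fixed $c_1>0$.

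Embed $T^1\cF$ in a Euclidean space. For each $j\ge0$ take an independent random translate of a cubical grid of small fixed mesh $\eta$. Call a contracting time $k$ \emph{good} if, for all $j\le k$, the vector $X_{-j}v$ is at distance at least $\eta'e^{-c_0(k-j)}$ from the walls of the $j$-th grid. This fails with probability at most $C\eta'/\eta$. Fix $\eta'$ small. By Markov's inequality and Fubini's theorem, we can choose the grids so that half of $\cA$, in measure, has at least $c_1n/2$ good times.

The \emph{$k$-atom} of $v$ is the set of vectors of $\Sigma$ which visit the same cubes as $v$ at the times $0,-1,\dots,-k$. Let $k$ be good for $v$, and apply Lemma \ref{cont} from time $-k$. The plaques of the atom contract uniformly from time $-k$ to time $0$. So $\nu$ on the atom is proportional, up to a bounded factor, to $\nu$ on the corresponding plaques at time $-k$. Moreover these include all plaques of $\Lambda$ within a fixed distance $\eta''$ of the plaque of $X_{-k}v$.

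\emph{A definite part of the atom misses $\cA$.} Take two elements of $\cA$ in the atom. Apply (\ref{back}) along the trajectory of $Y$ which ends at $x$. By the choice of $K$,
\begin{equation}\label{sep}
\rho_{-k}\le C_2^kr+C'|s_{-k}|^K,
\end{equation}
at a point close to $\pi X_{-k}v$, with $C'$ independent of $k$.

Leafwise balls of large radius are almost dense in $\Lambda$. So (NI) and compactness give $\eta_1>0$ with the following property. Within $\eta''$ of any plaque of $\Lambda$ there are two balls of plaques, of radius $\eta_1$ and centered in $\Lambda$, such that $\rho\ge\eta_1+C'|s|^K$ on the unit ball for any pair with one member in each. Since $C_2^kr\le\sqrt r<\eta_1$, inequality (\ref{sep}) shows that $\cA$ misses one of the two balls. The concentric ball of half the radius accounts for a proportion at least $c$ of the atom.

\emph{Iteration.} Call a $k$-atom good if $k$ is good for some point of $\cA$ in it. For $L$ large and fixed, a good atom of depth at least $k+L$ has diameter less than $\eta_1/2$ at time $-k$. It meets $\cA$, so it avoids the smaller ball above. Along each nested sequence of atoms, select successively the first good atom at least $L$ deeper than the previous one. The measure of the set of points with $m$ selected atoms decreases by a factor $1-c$ when $m$ increases by one. Hence $\nu(\cA)\le C(1-c)^{c_1n/(2L)}+Ce^{-cn}$.
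\end{proof}

\section{Cancellation at high frequency}

The aim of this section is the following estimate.

\begin{prop}\label{high}
Suppose that every $\Lambda_i$ represented in $\cP$ satisfies (NI). There are $\delta,C_*>0$ such that $\|\psi\|\le|z|^{C_*}\|(z-X)\psi\|$ whenever $|\re z|\le\delta$ and $|z|$ is large.
\end{prop}

\subsection{Reduction to oscillatory integrals}

Let $b=\operatorname{Im}z$, which we may assume positive. Divide the plaques of $\Lambda$ in a chart into $O(b^{\alpha/4})$ \emph{cells}. We do this so that plaques of one cell are $O(b^{-\ep_0})$-close in every $C^k$ norm on bounded regions, with $\ep_0>0$ fixed. Fix a cell $\cC$ and $p\in\cC$.

Let $\gamma_y$ be the geodesic of a point $y$ in the initial horosphere of $p$. Put $G=\{y:\sP(y)\le b^{\ep_0/2}\}$. Its complement has local measure $O(b^{-a\ep_0/2})$. For $y\in G$, the plaques of $\cC$ stay $O(b^{-\ep_1}e^{-ct})$-close along $\gamma_y$ in every $C^k$ norm, for some fixed $\ep_1>0$. Choose an integer $N\sim C\log b$ such that they are $O(b^{-3})$-close after time $N/2$. For $p'\in\cC$ and $y\in G$ define
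$$\Phi_{p'}(y)=\lim_{t\to\infty}(\beta'-\beta)(\gamma_y(t)).$$

We need nested partitions of the horosphere, of levels $t=0,\dots,2N$. For an atom $Q$ of level $t$, we want $\phi_tQ$ to have diameter at most $1/4$ and to contain a ball of fixed radius. As in \cite{C}, choose a maximal $\frac1{20}$-separated set in the horosphere at each time $t$. Attach each point of the set for $t+1$ to the nearest point of the set for $t$. Then take unions of the Voronoi cells of level $2N$ along the resulting tree. Since the charts are small, we can arrange that one atom $W$ of level $0$ contains all the relevant shadows. We give $W$ its normalized volume, and write $\EE_Q$ for the mean over an atom $Q$.

\begin{lemm}\label{compare}
Suppose $|\psi|_{2,z}=1$, $|\re z|\le\delta$ and $\|(z-X)\psi\|\le b^{-C_3}$, with $\delta$ small and $C_3$ large. Given $g$ with $\|g\|_{C^3}\le1$, there is a function $h$ on $W$, vanishing outside $G$, such that $|h|\le Cb^{C\delta}$ and
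$$\ell^z_{p',g}(\psi)=\EE_W\big(he^{-ib\Phi_{p'}}\big)+O(b^{-c\ep_0})\qquad\text{for all }p'\in\cC.$$
\end{lemm}

\begin{proof}
Lemma \ref{LY} gives $\|\psi\|\le Cb^2$. Apply (\ref{push}) to $p$ and $p'$, with $T=C\log b$ and $C$ large. By Lemma \ref{cont}, a piece of $p$ on whose shadow $\sP_T\le Cb^{\ep_0/2}$ corresponds to a piece of $p'$, and conversely. The correspondence is injective, because each of the two pieces is recovered by following the backward gradient lines of the other. The unmatched pieces, on either side, have total weight $O(b^{-a\ep_0/2})$.

Matched test functions differ by $O(w_jb^{-\ep_0/2})$ in $C^0$. By (\ref{pieces}) and interpolation, they differ by $O(w_jb^{-\ep_0/6})$ in $C^2$. The matched plaques are $b^{-10/a}$-close. On them $\beta'-\beta=\Phi_{p'}(y)+O(b^{-10})$ for every $y\in S_j\cap G$. Using $[\psi]\le Cb^2$, we may therefore replace the $j$-th term for $p'$ by $e^{-z\Phi_{p'}(y)}\ell^z_{p_j,g_j}(\psi)$.

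Now $|\ell^z_{p_j,g_j}(\psi)|\le Cw_je^{\delta T}$ and $\Phi_{p'}=O(b^{-\ep_0/2})$. So we can take $h$ to be the volume of $W$ times
$$\sum_jw_j^{-1}\ell^z_{p_j,g_j}(\psi)\,1_{S_j\cap G}.$$
The parts of the shadows outside $G$ contribute $O(e^{\delta T}b^{-a\ep_0/2})$.
\end{proof}

\subsection{Regular levels}

Let $y\in G$, let $Q$ be its atom of level $t$, and let $p',p''\in\cC$. Continue both plaques to time $t$, and form $\zeta,\theta$ with $p'$ as the base. Let $D_Q$ be the unit disc in $\{\beta'=t\}$ centered next to the center of $\phi_tQ$. Let $y_t\in D_Q$ be the point next to $\gamma_y(t)$. For an integer $k_1>k_0$ chosen below, and taking $\theta$ modulo constants, put
$$\sD_t(p',p'')=|\zeta|+\|\theta\|_{C^{k_1}(D_Q)},\qquad \hat\rho_t=|\zeta|+|j^{k_1-1}_{y_t}(\theta|_{D_Q})|.$$

The number $\sD_t$ may drop by an arbitrarily large factor from one level to the next. The next lemma says that this is rare, simultaneously for all $p''$.

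\begin{lemm}\label{regular}
There are $k_1,N_0,C_1$ such that the following hold for $b$ large.

1) For given $p'$ and $Q$ of level at most $N$, all the pairs $(\zeta,\theta)$ lie within $b^{-3}$ of a linear space of dimension at most $N_0$.

2) For every small $\ep>0$ there are $L\ge1/\ep$, $A$ and $\delta_1>0$ with this property. Given $p'$, for all $y\in G$ outside a set of measure $b^{-\delta_1}$, all but $\ep N/L$ of the multiples $t\le N$ of $L$ are \emph{regular}. This means that, for all $p''\in\cC$ and $t\le t'\le t+2\ep N$,
\begin{equation}\label{harnack}
\sD_t\le AC_1^{t'-t}\hat\rho_{t'}+b^{-2}.
\end{equation}
\end{lemm}

\begin{proof}
\emph{Linearization.} We use Carleman's device of taking monomials as new unknowns. Put $\theta_j=\nabla^j\theta$ for $j\ge1$. Differentiating (\ref{transport}) expresses $\nabla_X\theta_j$ as a sum of three kinds of terms:
\begin{itemize}
\item terms linear in $\theta_1,\dots,\theta_j$;
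\item terms of degree at least two in $s,\theta_1,\dots,\theta_{j+1}$, containing some $\theta_i$;
\item a function of $s$ with Taylor series in $I$.
\end{itemize}
Work modulo terms of degree at least $K$. Let $\mathcal E^*$ be the span of $I$ and of those monomials which contain some $\theta_j$, but no $\theta_j$ with $j$ larger than their degree. This is a finite dimensional bundle, and by the list above it is preserved by $\nabla_X$.

Evaluation on the pair $(p',p'')$ gives a section $\sigma$ of $\mathcal E$. It solves a linear equation along the flow, independent of $p''$, up to terms of degree $K$. Fix $K$ so that these terms are $O(b^{-6})$ in every $C^k$ norm whenever the plaques are $b^{-\ep_1/2}$-close.

The section $\sigma$ has $\zeta$ and $d\theta$ among its components, up to such errors. Conversely, (\ref{div}) and (\ref{transport}) give, with jets taken along the horosphere,
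\begin{equation}\label{jets}
|j^m\sigma|\le C\big(|\zeta|+|j^{m+K}\theta|+b^{-6}\big).
\end{equation}

On unit discs, the linear flow for time $t$ multiplies $C^k$ norms by at most $C_kC_0^t$, where $C_0$ does not depend on $k$. For a section vanishing to order $m$ at the base point, with bounded derivatives, there is a further factor $e^{-cmt}$. On $m$-jets at a point the flow is invertible, with inverse bounded by $C(m)^t$.

\emph{Finite dimension.} Let $n_0\sim c\log b$, with $c$ so small that $C_0^{3n_0}\le b$ and that the plaques of $\cC$ are still $b^{-\ep_1/2}$-close at time $-n_0$. Consider the times $t_0=-n_0,0,n_0,\dots$. Let $V$ be the space of sections which are polynomials of degree at most $K'$ on the disc at time $t_0$, transported by the linear flow. Put $N_0=\dim V$.

Approximate $\sigma$ at time $t_0$ by its Taylor polynomial at the backward image of $y_{t_0+n_0}$. For $K'$ large and fixed, the error is $O(b^{-4})$ in every $C^k$ norm, on the discs of all levels between $t_0+n_0$ and $t_0+3n_0$. This proves 1). We set $k_1=N_0+K+k_0+1$.

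It remains to prove, for most multiples $t$ of $L$ in $[t_0+n_0,t_0+2n_0]$, that
\begin{equation}\label{goal}
\|\sigma\|_t\le A|j^{N_0}_{y_t}\sigma|\qquad\text{for all }\sigma\in V,
\end{equation}
where $\|\cdot\|_t$ is the $C^k$ norm on $D_Q$ and $k\ge k_1+2$. Indeed $y_t$ is within $o(1)$ of the backward image of $y_{t'}$. So (\ref{goal}), the invertibility on $N_0$-jets and (\ref{jets}) give (\ref{harnack}), with $C_1=C(N_0)$. The approximation errors are harmless because $C_1^{2\ep N}\le b$ for small $\ep$.

\emph{Jets of high order suffice at most levels.} For $L$ large in terms of $k$, we have $\|\sigma\|_{t+L}\le(2C_0)^L\|\sigma\|_t$. On the other hand, $V$ injects into $K'$-jets at every point, and these shrink at most exponentially. So over the whole block, the logarithm of the volume of the unit ball of $V$ increases by at most $Cn_0$, with $C$ independent of $k$ and $L$.

Hence, for all but a proportion $\ep$ of the multiples $t$ of $L$, this increase between $t$ and $t+L$ is at most $CL/\ep$. Together with the upper bound, this gives $\|\sigma\|_{t+L}\ge e^{-CL/\ep}\|\sigma\|_t$ for all $\sigma\in V$. Taylor's formula also gives
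$$\|\sigma\|_{t+L}\le C_L|j^{k-2}_{y_t}\sigma|+\big(C_kC_0^Le^{-c(k-1)L}+o(1)\big)\|\sigma\|_t.$$
Choose $k$ large in terms of $\ep$, and then $L$. At these levels we obtain
\begin{equation}\label{highjet}
\|\sigma\|_t\le A_1|j^{k-2}_{y_t}\sigma|\qquad\text{for all }\sigma\in V.
\end{equation}

\emph{Jets of order $N_0$ suffice at most levels.} Consider any linear family of $C^{k-1}$ sections with $N_0$ parameters. At almost every point where $j^{k-2}$ is injective, so is $j^{N_0}$. To see this, suppose that $j^m$ and $j^{m+1}$ have the same rank on some set. Differentiating the vanishing minors at its density points shows that $j^{m+2}$ has that rank too, almost everywhere on the set. So the rank stabilizes by $m=N_0$.

Bases of $V$ normalized in $C^k$ form a precompact family in $C^{k-1}$. It follows that for $A$ large, the set of $y\in Q$ where (\ref{highjet}) holds and (\ref{goal}) fails has relative measure at most $\ep$, uniformly in $Q$. Up to changing $A_1$ and $A$ by a factor $2$, this event is determined at level $t+L'$, with $L'$ fixed. Apply Azuma's inequality in each residue class modulo $L'$. The event occurs at more than a proportion $2\ep$ of the levels only on a set of measure $O(e^{-cN})$. There are boundedly many blocks, and we conclude by renaming $\ep$.
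\end{proof}

For $p',p''\in\cC$ put $\Delta=\Phi_{p''}-\Phi_{p'}$. On an atom $Q$ meeting $G$, we extend $\Delta$ by the same limit wherever it exists, and by $0$ elsewhere.

\begin{lemm}\label{phase}
Let $Q$ have level $t\le N$ and meet $G$, and let $r\ge\max(\sD_t,b^{-3/2})$.

1) There is $\ep_2>0$ such that, for $m\le\ep_2\log b$, the function $\Delta$ is within $Cre^{-cm}$ of a function constant on the atoms of level $t+m$, outside a subset of $Q$ of relative measure $Ce^{-cm}$.

2) As $b\to\infty$, we have $\Delta=\theta-\Psi_\zeta+\mathrm{const}+o(r)$ in measure on $Q$, uniformly.

3) Suppose $t$ is regular for $p'$ and some $y\in Q$, and $r=\sD_t$. Then
$$c_Ar\le|\Delta(y')-\Delta(y'')|\le r/c_A$$
on a subset of $Q\times Q$ of relative measure at least $c_A>0$. The constant $c_A$ depends only on $A$.
\end{lemm}

\begin{proof}
For 1), apply Lemma \ref{tail} from time $t$, at the points where $\sP\le e^{c'm}$, with $c'$ small.

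For 2), note that on a bounded time interval (\ref{transport}) differs from the linear equation $X\theta=-\zeta(\bar E)$ by $o(r)$. Lemma \ref{tail} controls the rest of the orbit.

For 3), argue by contradiction. Extract a limit of $(\zeta,\theta)/r$, with $\theta$ converging in $C^{k_1-1}$. By (\ref{harnack}) with $t'=t$, either the limiting $\zeta$ is nonzero, or the limiting $d\theta$ has a nonzero jet at the limit of $y_t$. In the first case $\theta-\Psi_\zeta$ is not almost everywhere constant on any ball, by Proposition \ref{ideal}. In the second case, with $\zeta=0$, it is not constant on any ball close to that point. The deeper atoms containing $y$ provide balls in $\phi_tQ$ which are as close to $y_t$ as we wish, with radius bounded below accordingly. With 2) and bounded distortion, this is a contradiction.
\end{proof}

We deduce a covering property. There is $R_1$, depending on $A$, such that the following holds for $b$ large, $R\ge1$ and $r\ge b^{-3/2}$.

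\medskip\noindent
(D) \emph{Suppose $t$ is regular for all members of a subset of $\cC$, and $\sD_t\le Rr$ for all pairs in it. Then it is a union of at most $(R_1R)^{2N_0}$ sets in which $\sD_t<r$ for all pairs.}
\medskip

By iteration it suffices to cover by $R_1^{2N_0}$ sets when $R=R_1/2$, and then to enlarge $R_1$. Take one member as the base. By Lemma \ref{regular}, the pairs $(\zeta,\theta)$ are covered by $(CR_1/\eta)^{N_0}$ balls of radius $\eta r$. For two plaques in one ball, part 2) of Lemma \ref{phase} shows that $\Delta$ is within $C_A\eta r$ of a constant, outside a set of relative measure $c_A/4$. If $\eta$ is small in terms of $A$, part 3) forces $\sD_t<r$. Now take $R_1$ large.

\subsection{Counting resonant plaques}

\begin{prop}\label{count}
There is $\delta_0>0$ such that, for $b$ large and every $h$ vanishing outside $G$ with $|h|\le1$, the set
$$\cA=\{p'\in\cC:|\EE_W(he^{-ib\Phi_{p'}})|\ge b^{-\delta_0}\}$$
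satisfies $\nu(\cA)\le b^{-\alpha/2}$.
\end{prop}

\begin{proof}
The constants are chosen in the following order. First comes a small $\ep$, which determines $L,A,\delta_1,c_A,R_1$. Enlarge $A$ so that (\ref{harnack}) holds with $\sD_{t'}$ in place of $\hat\rho_{t'}$. Then choose $L_1\ge2L+\log(2AR_1)$, put $\eta_0=c_A/(2AC_1^{L_1})$, and choose $\ep'\le\ep/L_1$ small. Then comes a small $\eta$, and finally $\delta_0$.

\emph{Most levels are resonant.} For $p'\in\cA$, let $M_t$ be the conditional expectation of $he^{-ib\Phi_{p'}}$ at level $\min(t,2N)$. Fix $q<1$ close to $1$. For an atom $Q$ of level $t$, put
$$H(Q)=(1-q)\sum_{m\ge0}q^m\,\EE_Q|M_{t+m}|^2 .$$
Call $Q$ \emph{resonant} if $b^{-4\delta_0}\le H(Q)\le(1+\eta)|M_t|^2$.

Let $H^+(Q)$ be the mean of $H$ over the children of $Q$. Then $H=(1-q)|M_t|^2+qH^+$ and $|M_t|^2\le H\le1$. So $H^+\ge H$ always. If $H>(1+\eta)|M_t|^2$, then $H^+\ge(1+\eta_1)H$, for some $\eta_1>0$ depending on $\eta$.

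Consider the probability on $W$ with density $\prod_{t\le N}H(Q_{t+1})/H^+(Q_t)$, where $Q_t$ is the atom of $y$. Up to level $t$, its density is at most $b^{2\delta_0}H(Q_t)(1+\eta_1)^{-n}$, where $n$ counts the earlier levels with $H>(1+\eta)|M|^2$. So this probability gives mass at most $b^{-2\delta_0}$ to the event that $H$ falls below $b^{-4\delta_0}$. It gives mass at most $b^{2\delta_0}(1+\eta_1)^{-\ep'N}$ to the event $n\ge\ep'N$. For $\delta_0$ small, there is therefore a set of $y$, of volume at least $b^{-2\delta_0}/2$, for which all but $\ep'N$ of the levels $t\le N$ are resonant.

Remove from this set the complement of $G$ and the exceptional set of Lemma \ref{regular}. Half of it remains if $\delta_0$ is small. By Fubini's theorem, one $y$ belongs to these sets for a proportion $b^{-2\delta_0}/4$ of $\cA$. There are at most $e^{C\ep N}$ possibilities for the sets of regular and of resonant levels. So we obtain $\cA'\subset\cA$, whose members all have the same regular levels and the same resonant levels along $y$, with
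\begin{equation}\label{Aprime}
\nu(\cA)\le Cb^{2\delta_0}e^{C\ep N}\nu(\cA').
\end{equation}

\emph{A gap.} We claim that at a level $t$ which is both regular and resonant, no pair in $\cA'$ satisfies $\eta_0\le b\sD_t\le c_A$.

Suppose some pair does. Put $\chi=e^{-ib\Delta}$ on $Q=Q_t$, and let $\chi_m$ be its conditional expectation at level $t+m$. Lemma \ref{phase} gives $|\chi_0|\le1-c(\eta_0,A)$, and $\|\chi-\chi_m\|_{L^2(Q)}\le Ce^{-cm}$ for $m\le m_1=\lfloor\ep_2\log b\rfloor$. Let $M',M''$ be the two martingales. By orthogonality of martingale differences,
$$M''_t=\chi_0M'_t+\sum_{m<m_1}\EE_Q\big[(M'_{t+m+1}-M'_{t+m})(\chi_{m+1}-\chi_m)\big]+O(e^{-cm_1}).$$
Resonance gives $\EE_Q|M'_{t+m+1}-M'_{t+m}|^2\le C\eta q^{-m}|M'_t|^2$ and $|M'_t|\ge b^{-2\delta_0}/2$. Since $q$ is close to $1$ and $\delta_0$ is small,
$$|M''_t|\le\big(|\chi_0|+C\sqrt\eta+o(1)\big)|M'_t|.$$
The same holds with the two plaques exchanged, using $\bar\chi$. For $\eta$ small this is impossible, which proves the claim.

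\emph{Covering.} We run through the regular levels in decreasing order, covering $\cA'$ by sets in which $b\sD_t<\eta_0$ for all pairs. The last regular level exceeds $N/2$, so one set suffices there.

Let $t<t'$ be consecutive regular levels. By (\ref{harnack}), in a set obtained at level $t'$ we have $b\sD_t\le2AC_1^{t'-t}\eta_0$. If $t'-t\le L_1$ and $t$ is resonant, the claim gives $b\sD_t<\eta_0$, and no splitting is needed. Otherwise (D) splits the set into at most $(2AR_1C_1^{t'-t})^{2N_0}$ parts.

The gaps longer than $L_1$ have total length at most $2\ep N$, so there are at most $2\ep N/L_1$ of them. The other steps that require splitting number at most $\ep N/L_1$, and have total length at most $\ep N$. Since $\log(2AR_1)\le L_1$, at the first regular level $t_1\le2\ep N$ we have at most $e^{C\ep N}$ sets, where $C$ does not depend on $\ep$.

Continue one of these sets to a chart at time $t_1$. This changes its measure by a factor at most $C^{t_1}$. All its pairs satisfy $\rho\le C/b$ on a transversal, so Proposition \ref{frost} applies. Hence $\nu(\cA')\le Ce^{C\ep N}b^{-\alpha}$. Since $N=O(\log b)$, (\ref{Aprime}) gives the result for $\ep$ and $\delta_0$ small.
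\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
Normalize $|\psi|_{2,z}=1$. By Lemma \ref{LY}, it suffices to derive a contradiction from $\|(z-X)\psi\|\le b^{-C_3}$, for $C_3$ large. Apply Lemma \ref{compare} and Proposition \ref{count} in each of the $O(b^{\alpha/4})$ cells. For $\delta$ small, this gives $\delta_2>0$, independent of $\delta$, such that
$$\int|\ell^z_{p,g}(\psi)|\,d\nu_i(p)\le b^{-\delta_2}\|g\|_{C^3}.$$

Any $g$ with $\|g\|_{C^2}\le1$ is within $Cb^{-\ep}$, in $C^1$, of a fixed cutoff times a trigonometric polynomial of degree $b^\ep$ with bounded coefficients. Lemma \ref{LY} gives $|\psi|_{1,z}\le C$. For $\ep$ small we obtain $\int\mathsf a_2\,d\nu_i\le b^{-\delta_3}$, with $\delta_3>0$ independent of $\delta$.

Finally apply Lemma \ref{sup} with $n=C\log b$ and $C$ large. For $\delta$ small and $C_3$ large it gives $|\psi|_{2,z}=o(1)$, a contradiction.
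\end{proof}

\section{Exponential mixing and its obstruction}

\subsection{The non-integrable case}

\begin{proof}[Proof of Theorem \ref{t1}]
We use only (NI). Take for $\cP$ the plaques of $\Lambda_i$ in part 1), and all plaques in part 2).

Suppose $ib\ne0$ is an eigenvalue. Letting $n\to\infty$ in Lemma \ref{sup} shows that its eigenvectors do not vanish on all the $\Lambda_i$. The projector is the Abel limit of the flow, so this limit is nonzero in some $L^2(\mu_i)$. Thus $ib$ is an eigenvalue of the ergodic flow $(X_t,\mu_i)$, and so are all its integer multiples. Each multiple gives a nonzero Abel limit for some smooth function, and hence is an eigenvalue in $\cB$. This contradicts Proposition \ref{high}.

After decreasing $\delta$, the resolvent is therefore holomorphic in $|\re z|\le\delta$, except for the simple pole at $0$, and grows at most polynomially. For smooth $\varphi$ and $m>C_*+1$,
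$$\ell_{p,g}(\varphi\circ X_t)=\frac1{2\pi i}\int_{\re z=\delta}\frac{e^{zt}}{(1-z)^m}\,\ell_{p,g}\big(\sR(z)(1-X)^m\varphi\big)\,dz.$$
Shift the contour to $\re z=-\delta$. Smoothing $\varphi$ at a scale $e^{-\ep t}$ and decreasing $\delta$ again, we obtain
\begin{equation}\label{decay}
\Big|\ell_{p,g}(\varphi\circ X_t)-\sum_i\mu_i(\varphi)\int_{p\cap B_i}g\Big|\le Ce^{-\delta t}\|g\|_{C^1}\|\varphi\|_{C^1}.
\end{equation}
Integrating against $\nu_i$ proves 1).

For 2), average the radius of the sphere with a bump function of width $e^{-\ep t}$. This changes the integral by $O(e^{-\ep t}\|\varphi\|_{C^1})$. At time $t/2$, cut the resulting measure into pieces, whose $C^1$ norms have sum $O(e^{2\ep t})$. On each piece the distance to $x$ is $O(e^{-ct})$-close to a Busemann function of the same leaf. By Lemma \ref{cont}, replacing the one by the other costs $O(e^{2\ep t-ct}\|\varphi\|_{C^1})$, uniformly at all later times. Now apply (\ref{decay}) for the remaining time $t/2$. Letting the later time tend to infinity in Ces\`aro mean shows that the main term is $\sum_if_i(x)\mu_i(\varphi)$, up to the same error. Take $\ep$ small.
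\end{proof}

\subsection{The integrable case}

\begin{proof}[Proof of Theorem \ref{t2}]
If every $\Lambda_i$ satisfies (NI), we are in case 1). So suppose that some $\Lambda$ does not. Then $\pi$ is injective on $\Lambda$ and $\pi(\Lambda)$ is pointed. Its leaves have trivial or cyclic fundamental group, so they are noncompact and have at most two ends.

Duminy's theorem \cite{CC} states that an exceptional minimal set of a transversely oriented $C^2$ foliation of codimension one contains a leaf with a Cantor set of ends. Passing to a double cover if necessary, we conclude that $\pi(\Lambda)=M$ in codimension one too. Thus $\cF$ is minimal, and $\Lambda$ is the graph of a continuous vector field on $M$.

\emph{We have $\rho=O(|s|^K)$ for every $K$.} Otherwise there are $K_1$ and pairs with $s\to0$ such that $\rho\ge|s|^{K_1}$ at some point. Fix a small $\ep>0$. On the ball of radius $|s|^\ep$ about this point, $d\theta$ is within $|s|^{2K_1}$ of a polynomial of bounded degree. By (\ref{div}), $|\zeta|$ changes there by a bounded factor, up to $O(|s|^{2K_1})$. So $\rho\ge c|s|^{K_1}$ on a smaller ball of radius $c|s|^\ep$.

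Flow this ball forward along $Y$, for times up to $C\ep\log(1/|s|)$. For $s$ small, the image contains a ball of any prescribed radius. On that ball the transverse displacement is at most $|s|^{1/2}$, and (\ref{back}) gives $\rho\ge|s|^{K_1+1}$. The two plaques are close there, since the vector field is continuous. This is (NI), a contradiction.

\emph{Construction of the form.} In a chart, let $\beta_s$ be the Busemann function of the plaque $s$, vanishing at the center. For the pair $(\beta_s,\beta_{s'})$, the function $\theta$ equals a constant $\tau(s,s')$ up to $O(|s-s'|^K)$. Given three nearby plaques, follow them along one geodesic with $\sP\le C$. The limits $\Delta$ are additive, so Lemma \ref{tail} gives, for every $K$,
$$\tau(s,s'')-\tau(s,s')-\tau(s',s'')=O\big(\operatorname{diam}\{s,s',s''\}^K\big).$$
The sums of $\tau$ over dyadic subdivisions of a segment therefore converge. Subdividing a triangle into $4^m$ similar triangles shows that the limits are additive. Hence $\tau(s,s')=F(s')-F(s)+O(|s-s'|^K)$ for some continuous function $F$.

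Near each plaque, the function $(x,s)\mapsto\beta_s(x)-F(s)$ agrees to all orders with $\beta+u$ plus a constant. It thus has Taylor expansions of every order, with continuous coefficients and uniform remainders. By the converse of Taylor's theorem, it is smooth. Its differential is $d\beta$ along the leaf and the linear part of $u$ in the normal direction, so it does not depend on the chart. These differentials define the required closed form $\omega$.

\emph{The form prevents rapid mixing.} Suppose such an $\omega$ exists. The graph of its leafwise dual is compact and saturated by center unstable leaves, so it carries the SRB measure $\mu$. On it $\pi^*\omega(X)=1$.

Let $m$ be the first Betti number of $M$. By Dirichlet's theorem, for every $\ep>0$ there are an integer $1\le n\le C\ep^{-m}$ and a closed form $\omega'$ of size $O(\ep)$ such that $n\omega+\omega'$ has integer periods. The function $f=\exp(2\pi i\int(n\omega+\omega'))$, lifted to $T^1\cF$, has $C^1$ norm $O(\ep^{-m})$. On the support of $\mu$ it satisfies $Xf=2\pi i(n+O(\ep))f$. So $\mu(f)=O(\ep)$, and the correlation of $f$ with $\bar f$ at time $c/\ep$ has modulus at least $1/2$. This excludes any bound $Ct^{-2m-1}\|\varphi\|_{C^1}\|\varphi'\|_{C^1}$, and in particular case 1).
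\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Hypothesis (N) holds by \cite{AY}. In case 2) of Theorem \ref{t2}, approximate $\omega$ by a closed form with rational periods, as in Tischler's theorem. Its kernel defines a fibration over the circle, transverse to $\cF$. The leaves of $\cF$ cut a line field on each fiber, so the fiber is a torus or a Klein bottle.
\end{proof}

\begin{exam}
Take the suspension of a hyperbolic automorphism of the $2$-torus, with its Sol metric, and let $\cF$ be the weak unstable foliation. It has codimension one, hyperbolic leaves and no transverse invariant measure, so it satisfies the hypotheses of \cite[Theorem 4]{BGM}. The differential of the suspension time is a closed form as in Theorem \ref{t2}. On its attractor the foliated geodesic flow is the suspension flow, which is not mixing. So the exceptional case cannot be removed from either theorem.
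\end{exam}

\end{document}
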